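\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Bipartite Maximal Fractional Matchings\\ in Logarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a maximal fractional matching in a bicoloured graph of maximum degree $\Delta$ can be found in $O(\log\Delta)$ communication rounds, independently of the number of nodes. The algorithm is deterministic, uses no identifiers, and allows arbitrary integer capacities on the nodes. The best previous bound independent of the number of nodes was $O(\Delta)$, and linear dependence on $\Delta$ is known to be necessary if the colouring is not given or if the matching has to be integral.

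We also prove a matching lower bound of $\Omega(\log\Delta)$ rounds, which holds for randomised algorithms with unique identifiers. The local complexity of the problem is therefore $\Theta(\log\Delta)$.
\end{abstract}

\section{Introduction}

Suppose that the sellers and buyers of a divisible good are linked by a large network. They want to trade until no seller with stock left is adjacent to a buyer with demand left. This can be done by a \emph{local algorithm} \cite{linial,naor}, whose running time depends on the maximum degree $\Delta$ but not on the size of the network. If each seller approaches its neighbours one at a time, $O(\Delta)$ rounds are enough.

The task is that of finding a \emph{maximal fractional matching} in a bipartite graph with a known bipartition. Two closely related problems require $\Omega(\Delta)$ rounds: maximal fractional matching in general graphs \cite{ghs}, and maximal integral matching with a known bipartition \cite{bbhors}. Neither lower bound covers our problem. Its complexity has remained open between $\Omega(\log\Delta/\log\log\Delta)$ \cite{kmw} and $O(\Delta)$ \cite{hkp}. In this paper we improve both bounds and close the gap.

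\subsection{Fractional Matchings}

A \emph{bicoloured} graph is a simple bipartite graph $\G=(R\cup B,E)$ in which every edge joins a \emph{red} node of $R$ to a \emph{blue} node of $B$. We write $n$ for the number of nodes and $\Delta\ge2$ for an upper bound on the degrees. Each node $v$ has a positive integer \emph{capacity} $c(v)$.

For a function $x\colon E\to\mathbb{R}_{\ge0}$, the \emph{residual} of a node $v$ is
\[
    r(v)=c(v)-\sum_{e\ni v}x(e).
\]
We call $x$ an \emph{edge packing} if no residual is negative. A node is \emph{saturated} if its residual is zero.

\begin{definition}
An edge packing is \emph{maximal} if every edge has a saturated endpoint. A \emph{maximal fractional matching} is a maximal edge packing for $c\equiv1$.
\end{definition}

\subsection{Model of Distributed Computing}\label{sec:model}

The nodes of $\G$ are processors and the edges are links. In one \emph{round}, every node exchanges a message with each neighbour and updates its state. After the last round, every node announces the values $x(e)$ of its incident edges; the two endpoints of an edge must agree. The running time is the number of rounds.

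Our algorithms work in the \emph{port-numbering model} \cite{angluin}. The nodes are deterministic and have no identifiers. A node knows its colour, its capacity and $\Delta$, and it refers to its incident edges by numbers $1,2,\ldots$ that are chosen by an adversary.

Our lower bound holds in the stronger \emph{randomised LOCAL model}. There a node also knows $n$, has a unique identifier from $\{1,\ldots,n\}$, and has private random bits. The output must be correct with probability at least $1-1/n$.

\subsection{Statement of Results}

Our main result reduces the running time exponentially.

\begin{theorem}\label{thm:main}
In the port-numbering model, a maximal edge packing of a bicoloured graph can be found in $O(\log\Delta)$ rounds. In particular, so can a maximal fractional matching.
\end{theorem}

The hidden constant is absolute; the running time depends neither on $n$ nor on the capacities. All values $x(e)$ are multiples of $(4\Delta)^{-55}$. In other words, the good does not have to be divisible, as long as each participant has polynomially many units to sell or buy. We have not optimised the exponent.

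\begin{theorem}\label{thm:integral}
If all capacities are at least $(4\Delta)^{55}$, then an integer-valued maximal edge packing of a bicoloured graph can be found in $O(\log\Delta)$ rounds in the port-numbering model.
\end{theorem}

No local algorithm is faster than that of Theorem~\ref{thm:main} by more than a constant factor.

\begin{theorem}\label{thm:lower}
Suppose that an algorithm in the randomised LOCAL model finds a maximal fractional matching in $t$ rounds in every bicoloured graph of maximum degree at most $\Delta$. Then $t>(\log_2\Delta-39)/7$.
\end{theorem}

\subsection{Overview}

Section~\ref{sec:motivation} compares the problem with its neighbours and explains the idea of the algorithm, and Section~\ref{sec:related} discusses earlier work. Our main tool is an algorithm that separates positive charges from negative ones in an anonymous network. It is described in Section~\ref{sec:algorithm} and analysed in Section~\ref{sec:analysis}. We derive Theorems \ref{thm:main} and~\ref{thm:integral} from it in Section~\ref{sec:applications}, and prove Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. The proofs use no results from the literature.

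\section{Motivation and Implications}\label{sec:motivation}

\subsection{Bicoloured vs.\ General}

For approximating a maximum fractional matching, a $2$-colouring is of no help: one can always solve the problem in the bipartite double cover and average the two copies of each edge. Averaging does not preserve maximality, and Theorem~\ref{thm:main} shows that no other efficient reduction can take its place. In general graphs, a local algorithm for maximal fractional matching needs $\Omega(\Delta)$ rounds \cite{ghs} and denominators of size at least $2^{\lfloor\Delta/2\rfloor}$ \cite{dahal}. With a $2$-colouring, logarithmic time and polynomial denominators can be had together.

\subsection{Fractional vs.\ Integral}

Consider integer-valued maximal edge packings of bicoloured graphs in which all nodes have the same capacity $c$. For $c=1$ these are the maximal matchings, and a local algorithm needs $\Omega(\Delta)$ rounds \cite{bbhors,brandt}. By Theorem~\ref{thm:integral}, this lower bound does not extend to all $c$ polynomial in $\Delta$. Indivisibility makes the problem hard only when the units are coarse.

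\subsection{Maximal vs.\ Almost Maximal}

It is well known how to ensure quickly that every edge has an endpoint with a very small residual \cite{kvy}. Unfortunately, the small residuals form a new instance of the same problem. If we only ever increase $x$, their being small gives no advantage.

We therefore begin by placing a small deposit on each edge, so that $x$ can later be decreased as well. Think of a red residual as a positive charge and a blue residual as a negative charge. Changing $x(e)$ moves charge across $e$. Once the charges are much smaller than the deposits, they can be moved in either direction, and it remains to take opposite charges away from each other.

This is easy near a ball that holds no charge. The distance from such balls divides the network into layers, and we can send the two signs to different layers. The difficulty is to create empty balls without identifiers or randomness. Here the obstacle itself helps: wherever opposite charges are close, their signs break symmetry well enough to merge a constant fraction of the charges in some nearby ball. A ball of constant radius has $\Delta^{O(1)}$ nodes, so after $O(\log\Delta)$ phases every remaining conflict has an empty ball in its vicinity.

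\section{Related Work}\label{sec:related}

\subsection{Maximal Edge Packings}

The proposal algorithm of Ha\'n\'ckowiak et al.\ \cite{hkp} finds a maximal matching of a bicoloured graph in $O(\Delta)$ rounds. In general graphs, \AA strand et al.\ \cite{astrand09} find a maximal fractional matching in $O(\Delta^2)$ rounds. \AA strand and Suomela \cite{astrand10} find a maximal edge packing in $O(\Delta+\log^*W)$ rounds, where $W$ is the largest capacity. The motivation in these two papers is that the saturated nodes form a $2$-approximation of a minimum-weight vertex cover. Other algorithms for this approximation avoid the linear dependence on $\Delta$, but their running time grows with $n$ \cite{benbasat,ky}. We know of no earlier local algorithm that finds a maximal fractional matching of a bicoloured graph in $o(\Delta)$ rounds.

\subsection{Truncated Proposal Algorithms}

Khuller et al.\ \cite{kvy} compute almost maximal edge packings by letting each node divide its residual evenly among its edges. Feuilloley et al.\ \cite{fhs} use their algorithm in place of bipartite maximal matching for fractional load balancing. Bar-Yehuda et al.\ \cite{bcs} obtain a running time independent of $n$ by showing that in each iteration a node loses either much of its residual or many of its edges. Flor\'een et al.\ \cite{fkps} likewise stop the Gale--Shapley algorithm early and bound the remaining potential of the proposers in terms of lost edges. Our Lemma~\ref{lem:propose} is a version of these known arguments. The new part of the upper bound is the passage from an almost maximal packing to a maximal one.

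\subsection{Lower Bounds}

A maximal fractional matching is a $2$-approximation of a maximum one. Hence the $\Omega(\log\Delta/\log\log\Delta)$ bound of Kuhn et al.\ \cite{kmw} applies to our problem, by way of the double cover. As they do, we construct a graph from classes of nodes that take long to tell apart.

Khoury and Schild \cite{khoury} prove an $\Omega(\min\{\log\Delta,\log_\Delta n\})$ bound for randomised maximal matching, and Balliu et al.\ \cite{bdo} extend it to variants with a restricted set of fractional values. We borrow their strategy of showing that a maximal solution is nearly perfect, whereas the output of a fast algorithm is not. For unrestricted values, regular graphs are trivial, so we need different instances; we also replace round elimination by a direct calculation. Lemma~\ref{lem:spectral} is a form of the known spectral bound on correlations produced by local rules on trees; see Backhausz et al.\ \cite{bsv}.

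\section{Algorithm}\label{sec:algorithm}

In this section and the next, the network is any connected port-numbered graph of maximum degree at most $\Delta$; colours are not needed. Each node $v$ holds an integer \emph{charge} $z(v)$. The node is \emph{positive} if $z(v)>0$, \emph{negative} if $z(v)<0$, and \emph{charged} in either case. A charge can be moved along a path, after which it is added to the charge at the destination. The charges are \emph{separated} if every positive node is at distance at least $4$ from every negative node.

The \emph{ball} of $v$ consists of the nodes within distance $3$ of $v$. We say that $v$ is \emph{empty} if its ball has no charged node, and \emph{mixed} if its ball has both a positive and a negative node. Anonymous nodes cannot count the nodes of a ball, so we count walks instead. Let $\kappa(v)$ be the number of walks of length at most $3$ from $v$ to a charged node. Then $\kappa(v)<\Delta^4$, and $v$ is empty if and only if $\kappa(v)=0$. Set
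\[
    \theta_i=(3/4)^i\Delta^4,
\]
and let $P$ be the least integer with $\theta_P<1$. Note that $P\le12\log_2\Delta$.

The algorithm consists of \emph{phases} $i=0,1,\ldots,P-1$ and a \emph{final move}.

\paragraph{Phase $i$.}
Steps 1--3 only read the charges; they are changed in Step~4.
\begin{enumerate}
\item \emph{Define transfers.} Every node at distance $d\in\{1,\ldots,7\}$ from the set of negative nodes chooses as its parent a neighbour at distance $d-1$ from that set. This gives disjoint trees of depth at most $7$, rooted at the negative nodes. In each tree, let $u_0$ be the root, and list the positive nodes $u_1,u_2,\ldots$ in depth-first order, following the port numbers. Each $u_k$ with $k\ge1$ has two possible \emph{transfers}:
\begin{itemize}
    \item a transfer of type $1$, with target $u_0$;
    \item a transfer with target $u_{k-1}$, of type $2$ if $k$ is odd and of type $3$ if $k$ is even.
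\end{itemize}
Define transfers of types $4$, $5$ and $6$ in the same way with the signs exchanged. Types $1$ and $4$ are called \emph{bulk} types.

\item \emph{Make requests.} A node is \emph{idle} if there is an empty node within distance $34$. Each node $v$ that is not idle acts as follows.
\begin{enumerate}
    \item If $v$ is not mixed but has a mixed neighbour, it requests type $1$ if the charges in its ball are positive, and type $4$ if they are negative.
    \item If $v$ is mixed and $\kappa(v)\le\theta_i$, it requests a type $j\in\{2,3,5,6\}$ that maximises the number of walks of length at most $3$ from $v$ to a node with a transfer of type $j$.
    \item Otherwise it makes no request.
\end{enumerate}

\item \emph{Grant requests.} The request of $v$ is \emph{granted} unless some node within distance $34$ of $v$ has requested a type with a smaller number.

\item \emph{Move.} If $v$ has a granted request of type $j$, then every node in the ball of $v$ that has a transfer of type $j$ sends its whole charge to the target of that transfer. A node that is addressed by several requests sends its charge once.
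\end{enumerate}

\paragraph{Final move.}
Let $L=200P+3$, and let $h(v)$ be the distance from $v$ to the set of empty nodes ($\infty$ if there are none). Every node with $1\le h(v)\le L$ points to a neighbour whose value of $h$ is smaller by one. Every charge at a node with $h(v)\le L$ follows these pointers. A positive charge stops at the first node with $h\equiv0\pmod 8$, and a negative charge at the first node with $h\equiv4\pmod 8$; this may be the node at which it starts. Charged nodes have $h\ge4$, so each charge stops after at most $7$ steps.

\section{Analysis}\label{sec:analysis}

By \emph{time $i$} we mean the start of phase $i$; time $P$ is the start of the final move. We write $\kappa_i$ for $\kappa$ at time $i$. Let $Z$ be an upper bound on the absolute values of the initial charges. The algorithm does not need to know~$Z$.

\subsection{Requests and progress}

We first check that granted requests do not disturb each other. A granted request \emph{involves} the nodes that it tells to send, and their targets. The target of a transfer is within distance $14$ of the sender. Hence a request of $v$ involves only nodes within distance $17$ of~$v$.

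\begin{lemma}\label{lem:consistent}
In each phase, all granted requests that involve a given node have the same type. No node both sends and receives, and no uncharged node receives.
\end{lemma}
\begin{proof}
Two granted requests that involve a common node are made within distance $34$ of each other, so they have the same type by Step~3. By Step~1, the target of a transfer of type $j$ is a charged node that has no transfer of type $j$ of its own.
\end{proof}

In particular, Step~4 is well defined and the set of charged nodes can only shrink. An empty node remains empty until time $P$.

\begin{lemma}\label{lem:granted}
If the request of $v$ is granted in phase $i$, then $\kappa_{i+1}(v)\le\theta_{i+1}$. If the request has a bulk type, then $v$ is empty at time $i+1$.
\end{lemma}
\begin{proof}
Suppose that the type is $1$; type $4$ is symmetric. As $v$ has a mixed neighbour, there is a negative node within distance $4$ of $v$. All charged nodes in the ball of $v$ are positive and within distance $7$ of that node. Hence they all have a transfer of type $1$ and send their charges. By Lemma~\ref{lem:consistent}, $v$ becomes empty.

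If the type is not a bulk type, then $v$ is mixed and $\kappa_i(v)\le\theta_i$. Each charged node in the ball of $v$ is within distance $6$ of a node of the opposite sign, so it has a transfer of type $2$, $3$, $5$ or $6$. Thus at least a quarter of the walks counted by $\kappa_i(v)$ end at nodes that send. These nodes become uncharged, and $\kappa_{i+1}(v)\le\frac34\theta_i$.
\end{proof}

The next lemma is the heart of the analysis. A given mixed node need not make progress, but some node close to it does.

\begin{lemma}\label{lem:progress}
Let $0\le i\le P$. If $v$ is mixed at time $i$, then there is a node $u$ with $\dist(u,v)\le200i$ and $\kappa_i(u)\le\theta_i$.
\end{lemma}
\begin{proof}
For $i=0$, take $u=v$. Assume the claim for $i$, and let $v$ be mixed at time $i+1$.

We first find a node $v'$ with $\dist(v,v')\le21$ that is mixed at time $i$. If no node in the ball of $v$ is involved in phase $i$, take $v'=v$. Otherwise some node within distance $3+17$ of $v$ makes a request in phase $i$, and that node is mixed or has a mixed neighbour.

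By induction, there is a node $u'$ with $\dist(u',v')\le200i$ and $\kappa_i(u')\le\theta_i$. If $u'$ is mixed at time $i$, let $w=u'$. Otherwise, let $w$ be the first node on a shortest path from $v'$ to $u'$ that is not mixed at time $i$. In both cases $\dist(w,v')\le200i$, and in phase $i$ the node $w$ either is idle or makes a request.

If $w$ is idle, let $u$ be an empty node within distance $34$ of $w$; then $\kappa_{i+1}(u)=0$. Suppose that $w$ makes a request. Any request that is not granted has a request of a smaller type within distance $34$. As there are six types, some node $u$ within distance $5\cdot34=170$ of $w$ has a granted request, and $\kappa_{i+1}(u)\le\theta_{i+1}$ by Lemma~\ref{lem:granted}. In both cases
\[
    \dist(u,v)\le170+200i+21\le200(i+1). \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:separated}
After the final move, the charges are separated.
\end{lemma}
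\begin{proof}
Consider a positive and a negative charge at time $P$. We show that they end at distance at least $4$ from each other. Recall that $h$ changes by at most one along an edge.

If both charges start at nodes with $h\le L$, their final values of $h$ differ by $4$ modulo $8$. If exactly one does, its final value of $h$ is a multiple of $4$ and hence at most $L-3$, while the other charge stays at a node with $h\ge L+1$.

If neither does, both stay in place. Were they within distance $3$, the node holding the positive charge would be mixed at time $P$. By Lemma~\ref{lem:progress} and $\theta_P<1$, it would be within distance $200P\le L$ of an empty node, a contradiction.
\end{proof}

\subsection{Traffic and running time}

The \emph{traffic} of an edge is the sum of the absolute values of all charges that cross it during the algorithm.

\begin{lemma}\label{lem:traffic}
The traffic of every edge is at most $\Delta^{47}Z$.
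\end{lemma}
\begin{proof}
Suppose that a node $u$ receives a bulk transfer because of a request of $v$. By Lemma~\ref{lem:granted}, $v$ is empty from then on. Every node within distance $17$ of $u$ is within distance $34$ of $v$, and is therefore idle in all later phases. Hence $u$ is not involved in any later phase.

Within a type that is not a bulk type, distinct senders have distinct targets. By Lemma~\ref{lem:consistent}, a node thus receives at most one such transfer per phase, and the sender has never received a bulk transfer. By induction, a node that has received no bulk transfer by time $i$ has $|z|\le2^iZ\le\Delta^{12}Z$.

A node receives bulk transfers in at most one phase. Its new charge is then a sum of fewer than $\Delta^8$ charges of the above kind, all from within distance $7$. Hence $|z|\le\Delta^{20}Z$ everywhere at times $0,\ldots,P$.

In each phase, and in the final move, charges travel along simple paths of length at most $14$. Thus fewer than $\Delta^{15}$ of them cross any given edge. The claim follows since $P+1\le2^P\le\Delta^{12}$.
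\end{proof}

\begin{lemma}\label{lem:time}
The algorithm runs in $O(\log\Delta)$ rounds in the port-numbering model.
\end{lemma}
\begin{proof}
The distance to a set of marked nodes, if it is at most $d$, is found by $d$ rounds of flooding. Walks are counted by summing over the neighbours three times. Parents and pointers are chosen by port number. The trees of Step~1 are rooted and have constant depth, so their nodes can be listed and their transfers carried out in $O(1)$ rounds. Thus each of the $P$ phases takes $O(1)$ rounds, and the final move takes $O(L)$ rounds.
\end{proof}

\section{Applications}\label{sec:applications}

We return to edge packings of bicoloured graphs. Set
\[
    Q=4\Delta,\qquad\epsilon=Q^{-53},
\]
and assume until Section~\ref{sec:proof-main} that all capacities are at least $Q^{55}$. We maintain an integer-valued edge packing $x$, initially zero. A node is \emph{live} if it is not saturated, and an edge is \emph{live} if both of its endpoints are.

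\subsection{Proposing and pruning}

We need two subroutines. Both of them only increase $x$.

\paragraph{Propose$(H)$,} for a set $H\subseteq E$, repeats the following $\lceil\log_4(2\Delta/\epsilon)\rceil=O(\log\Delta)$ times. Every red node $u$ with $d\ge1$ live edges in $H$ offers $\lfloor r(u)/d\rfloor$ along each of them. Every blue node goes through its offers in port order and accepts as much of each as its residual allows. The accepted amounts are added to $x$.

\begin{lemma}\label{lem:propose}
After Propose$(H)$, the red endpoint $u$ of every live edge of $H$ has $r(u)\le\epsilon c(u)$.
\end{lemma}
\begin{proof}
Let $r$ be the residual of $u$ and $d$ its number of live edges in $H$ before an iteration, and let $r'$ and $d'$ be the values after it. The offers on the $d'$ surviving edges were accepted in full, so $r'\le r-d'(r/d-1)$. Hence
\[
    r'd'\le rd\cdot\frac{d'}{d}\Bigl(1-\frac{d'}{d}\Bigr)+\Delta^2\le\frac{rd}{4}+\Delta^2 .
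\]
Initially $rd\le\Delta c(u)$. At the end, therefore, $rd\le\frac12\epsilon c(u)+\frac43\Delta^2$. The claim follows from $d\ge1$ and $\epsilon c(u)\ge Q^2$.
\end{proof}

\paragraph{Prune} has a red turn followed by a blue turn. In the turn of its colour, every live node $u$ checks whether it has a neighbour $v$ with $r(v)\ge2\Delta r(u)$. If so, it picks one such $v$ and adds $r(u)$ to $x(\{u,v\})$, which saturates~$u$.

\begin{lemma}\label{lem:prune}
Prune keeps $x$ an edge packing. Let $r$ denote the residuals before Prune. A node $v$ that is live afterwards has residual at least $r(v)/2$. An edge $\{u,v\}$ that is live afterwards has $r(v)<2\Delta r(u)$ and $r(u)<2\Delta r(v)$.
\end{lemma}
\begin{proof}
In the turn of the other colour, a node loses at most a fraction $1/(2\Delta)$ of its residual to each neighbour, and thus at most half in total. In its own turn it is saturated or unchanged. This proves the first two claims.

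For the third, let $u$ be the red endpoint. As $u$ did not act in the red turn, $r(v)<2\Delta r(u)$, and the residual of $u$ was still $r(u)$ at the start of the blue turn. The residual of $v$ was then at most $r(v)$, and $v$ did not act. Hence $r(u)<2\Delta r(v)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:integral}}

Define the \emph{level} of a red node $u$ as the integer $\ell$ with $Q^{2\ell}\le c(u)<Q^{2\ell+2}$. The algorithm is as follows.
\begin{enumerate}
\item Run Prune.
\item Add the deposit $\lfloor\min\{c(u),c(v)\}/Q\rfloor$ to every live edge $\{u,v\}$.
\item Let $H$ be the set of edges whose red endpoint has an even level. Run Propose$(H)$ and then Prune.
\item Run Propose$(E)$ and then Prune. Let $\G'$ be the graph formed by the edges that are now live and by their endpoints.
\item Set $z(u)=r(u)$ for the red nodes of $\G'$ and $z(v)=-r(v)$ for the blue nodes of $\G'$. Run the algorithm of Section~\ref{sec:algorithm} in each component of $\G'$.
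\item Every negative red node and every positive blue node sends its charge to one of its neighbours in $\G'$.
\item For each edge $e$ of $\G'$, add to $x(e)$ the net charge that was moved across $e$ from its red endpoint to its blue endpoint in Steps 5 and~6.
\end{enumerate}
All values are integers. By Lemma~\ref{lem:time}, the running time is $O(\log\Delta)$.

By Lemma~\ref{lem:prune}, after Step~1 the capacities at the two ends of a live edge differ by a factor less than $2\Delta$, and each live node $v$ has $r(v)\ge c(v)/2$. In Step~2 it spends at most $\Delta c(v)/Q=c(v)/4$, so it keeps $r(v)\ge c(v)/4$.

We claim that all red nodes in a component of $\G'$ have the same level. It suffices to consider red nodes $u$ and $u'$ with a common neighbour in $\G'$. Their capacities differ by a factor less than $4\Delta^2<Q^2$, so their levels differ by at most one. Suppose that the level of $u$ is even and that of $u'$ is odd, and consider the residuals just before Prune in Step~3. Lemma~\ref{lem:propose} gives $r(u)\le\epsilon c(u)$, while $u'$ has no edges in $H$ and still has $r(u')\ge c(u')/4$. Applying Lemma~\ref{lem:prune} to the two edges between them, we obtain the contradiction
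\[
    \frac{c(u')}{4}\le r(u')<4\Delta^2r(u)\le4\Delta^2\epsilon c(u)<16\Delta^4\epsilon c(u')<\frac{c(u')}{4}.
\]

Now fix a component of $\G'$, let $\ell\ge1$ be the level of its red nodes, and put $w=Q^{2\ell}$. All capacities in the component are at least $w/(2\Delta)$. Thus each of its edges received a deposit of at least $2w/Q^2$. On the other hand, by Lemmas \ref{lem:propose} and~\ref{lem:prune}, all its residuals after Step~4 are at most
\[
    Z=\epsilon Q^3w=Q^{-50}w.
\]

By Lemma~\ref{lem:traffic}, each edge of the component has traffic at most $\Delta^{47}Z$ in Step~5. Consequently, every charge has absolute value at most $(1+\Delta^{48})Z$ after that step. In Step~6 at most two charges cross an edge. Hence Step~7 changes each value $x(e)$ by at most
\[
    (\Delta^{47}+2+2\Delta^{48})Z\le Q^{48}Z=w/Q^2 .
\]
This is less than the deposit, so $x$ remains nonnegative.

Moving a net charge $\delta$ from a red node $u$ to a blue neighbour $v$ decreases both $z(u)$ and $-z(v)$ by $\delta$. Adding $\delta$ to $x(\{u,v\})$ does the same to $r(u)$ and $r(v)$. Thus in the end $r=z$ on the red nodes of $\G'$ and $r=-z$ on its blue nodes. After Step~6, no red node is negative and no blue node is positive. Therefore $x$ is an edge packing.

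It remains to check maximality. An edge outside $\G'$ has an endpoint that was saturated after Step~4. This endpoint is not in $\G'$, so Step~7 leaves it saturated. If an edge of $\G'$ had no saturated endpoint, it would join a positive and a negative node after Step~6. No charge moves more than one step in Step~6, so a positive and a negative node would have been within distance $3$ after Step~5. This contradicts Lemma~\ref{lem:separated}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

Multiply all capacities by $Q^{55}$, apply Theorem~\ref{thm:integral}, and divide the resulting packing by $Q^{55}$. \qed

\section{Lower Bound}\label{sec:lower}

Assume, for a contradiction, that $\mathcal{A}$ is a $t$-round algorithm as in Theorem~\ref{thm:lower} and that $\Delta\ge2^{7t+39}$. We build an infinite tree whose nodes have types, such that every red type is adjacent to every blue type many times. We show that some red type and some blue type must each be left unsaturated with noticeable probability. We then show that a local algorithm cannot keep the unsaturated nodes of these two types apart.

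Let $\tau=t+2$, let $j$ be the even number in $\{\tau,\tau+1\}$, and set
\[
    m=2^{4j+12},\qquad D=m\cdot20^{j/2+1},\qquad\eta=4^{-j}/128.
\]
Then $3D\le2^{7j+18}\le\Delta$ and $1/(2\sqrt m)=\eta$.

\subsection{The instance}

Let $s=(s_0,s_1,\ldots,s_{j+1})$ be a Markov chain on $\{-1,+1\}$ in which $s_0$ is uniform and $s_{i+1}=s_i$ with probability $3/4$. Thus
\begin{equation}\label{eq:chain}
    \Ex[s_{i+1}\mid s_0,\ldots,s_i]=s_i/2.
\end{equation}
Split $s$ into its even part $a=(s_0,s_2,\ldots,s_j)$ and its odd part $b=(s_1,s_3,\ldots,s_{j+1})$. The possible values of $a$ are the \emph{red types}, and those of $b$ are the \emph{blue types}.

Given one of the two parts, the $j/2+1$ coordinates of the other are independent, and the law of $s_i$ depends only on the adjacent coordinates $s_{i\pm1}$. The probabilities that occur are $1/10$, $1/2$ and $9/10$ in the interior of the chain, and $1/4$ and $3/4$ at its ends. All are multiples of $1/20$, so $D\Pr(b\mid a)$ and $D\Pr(a\mid b)$ are always integers and at least~$m$.

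Let $\T$ be the infinite $D$-regular tree in which, for all $a$ and $b$, a red node of type $a$ has $D\Pr(b\mid a)$ neighbours of type $b$, and a blue node of type $b$ has $D\Pr(a\mid b)$ neighbours of type $a$. Its type-preserving automorphisms act transitively on the nodes of each type, and on the edges between each pair of types. A red node has capacity $2+s_0$, and a blue node has capacity $2$.

Give every node, independently, a uniformly random port numbering and a random label; all labels have the same distribution. The \emph{view} of a node is its radius-$\tau$ neighbourhood with colours, capacities, ports and labels. The types are not part of the view.

\begin{lemma}\label{lem:simulation}
For a suitable distribution of labels, there is an edge packing $x$ of $\T$ such that the values of $x$ at a node are a fixed function of its view, and each edge has two unsaturated endpoints with probability at most~$\eta$.
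\end{lemma}
\begin{proof}
Replace each node $v$ by $c(v)$ \emph{copies} of capacity one, and each edge by a complete bipartite graph between the copies of its endpoints. Order the ports of a copy first by the port in $\T$ and then by the index of the adjacent copy. The degrees are at most $3D\le\Delta$. Fix a large $n$. The label of $v$ supplies each of its copies with random bits and an independent uniform identifier from $\{1,\ldots,n\}$. Run $\mathcal{A}$ on the copies, telling it that there are $n$ nodes.

For each incident edge $e$ of $\T$, the node $v$ adds up the values that its copies announce for the edges that replace $e$. If an output is undefined or negative, or if the sums total more than $c(v)$, it uses zeros instead. Let $x(e)$ be the smaller of the two numbers obtained at the endpoints of $e$. Then $x$ is always an edge packing. The outputs of the copies of $v$ depend only on the radius-$(t+1)$ neighbourhood of $v$, so the values of $x$ at $v$ depend only on its view.

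Fix an edge $\{u,v\}$. The copies of the nodes within distance $\tau$ of $u$ or $v$ form a finite graph whose size does not depend on $n$. With probability $1-O(1/n)$ their identifiers are distinct. In that case the graph can be completed to a legal $n$-node input on which the copies of $u$, of $v$ and of their neighbours behave as above. On this input $\mathcal{A}$ is correct with probability at least $1-1/n$. When it is, all copies of $u$ or all copies of $v$ are saturated, and $x$ saturates $u$ or $v$. It remains to take $n$ large enough.
\end{proof}

Fix this packing $x$. Write $p_a$ and $p_b$ for the probability that a node of type $a$ or $b$, respectively, is unsaturated.

\subsection{Residuals and correlations}

\begin{lemma}\label{lem:hidden}
Let $\bar x(s)$ be the expected value of $x$ on an edge whose endpoints have the types $a$ and $b$ that make up $s$. Then $\bar x(s)$ depends only on $s_0,\ldots,s_\tau$.
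\end{lemma}
\begin{proof}
Let the \emph{$h$-class} of a node consist of its colour and those coordinates of its type that have index at most $h$. The $0$-class determines the capacity. By the form of the conditional laws, the $(h+1)$-class of a node determines how many neighbours it has in each $h$-class.

For an edge $\{u,v\}$, consider the branch that is rooted at $v$, avoids $u$, and is cut off at depth $h$. We claim that, as a rooted tree with colours and capacities, it is determined by the $h$-classes of $u$ and $v$. This is clear for $h=0$. The $(h+1)$-class of $v$ gives the multiset of the $h$-classes of its neighbours. Removing that of $u$ leaves those of the children of $v$, and by induction these determine the depth-$h$ branches at the children. This proves the claim.

The two depth-$\tau$ branches of an edge contain the views of its endpoints, and the ports and labels are drawn without regard to the types. The lemma follows.
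\end{proof}

\begin{lemma}\label{lem:residual}
There are a red type $a$ and a blue type $b$ with $p_ap_b\ge4^{-j}/54$.
\end{lemma}
\begin{proof}
In this proof $\Ex$ is the expectation over the chain $s$. The expected residuals of nodes of types $a$ and $b$ are
\[
    \bar r(a)=2+s_0-D\,\Ex[\bar x\mid a]\ge0,\qquad
    \bar r(b)=2-D\,\Ex[\bar x\mid b]\ge0 .
\]
They have the same mean $\rho=2-D\,\Ex[\bar x]$. The coordinate $s_j$ belongs to $a$ and $s_{j+1}$ belongs to $b$. By Lemma~\ref{lem:hidden}, $\bar x$ is a function of $s_0,\ldots,s_j$. Hence \eqref{eq:chain} gives
\begin{align*}
    \Ex[s_j\,\bar r(a)]&=2^{-j}-D\,\Ex[s_j\bar x],\\
    \Ex[s_{j+1}\,\bar r(b)]&=-D\,\Ex[s_{j+1}\bar x]=-\tfrac12D\,\Ex[s_j\bar x].
\end{align*}
Eliminating $\bar x$, we obtain
\[
    2^{-j}=\Ex[s_j\,\bar r(a)]-2\,\Ex[s_{j+1}\,\bar r(b)]\le3\rho .
\]
Choose $a$ and $b$ with $\bar r(a)\ge\rho$ and $\bar r(b)\ge\rho$. Red residuals are at most $3$ and blue residuals at most $2$, so $p_ap_b\ge\rho^2/6\ge4^{-j}/54$.
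\end{proof}

\begin{lemma}\label{lem:spectral}
For every red type $a$ and blue type $b$ we have $p_ap_b\le\eta+1/(2\sqrt m)$.
\end{lemma}
\begin{proof}
Consider the forest induced in $\T$ by the nodes of types $a$ and $b$. All its degrees are at least $m$. Fix an edge $\{u,v\}$ of the forest. A \emph{rule} $F$ assigns to each node $w$ of the forest a bounded random variable $F_w$, as a function of the ports and labels of $\T$, in a way that commutes with the type-preserving automorphisms. Define
\[
    \langle F,G\rangle=\Ex[F_uG_u]+\Ex[F_vG_v],\qquad\|F\|^2=\langle F,F\rangle,
\]
and let $(KF)_w$ be the average of $F$ over the neighbours of $w$ in the forest. By transitivity on the edges,
\[
    \langle F,KG\rangle=\Ex[F_uG_v]+\Ex[F_vG_u]=\langle KF,G\rangle .
\]
Let $I_w$ indicate that $w$ is unsaturated, and set $Y_w=I_w-\Ex I_w$. Then $Y$ is a rule and $\|Y\|^2\le1/2$.

The variables $Y_w$ and $Y_{w'}$ are independent if $\dist(w,w')>2\tau$. Let $k>\tau$. A random walk of $2k$ steps in the forest ends within distance $2\tau$ of its start only if at least $k-\tau$ of its steps lead towards the start. Each step does so with conditional probability at most $1/m$, so this event has probability at most $4^km^{\tau-k}$. The two ends of the walk have the same type, so their covariance is at most their common variance. Therefore
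\[
    \|K^kY\|^2=\langle Y,K^{2k}Y\rangle\le4^km^{\tau-k}\|Y\|^2 .
\]

By the Cauchy--Schwarz inequality, $\|K^iY\|^2\le\|K^{i-1}Y\|\,\|K^{i+1}Y\|$ for $i\ge1$. If $\|KY\|>0$, the ratios of consecutive norms are thus nondecreasing, and
\[
    \biggl(\frac{\|KY\|}{\|Y\|}\biggr)^{2k}\le\frac{\|K^kY\|^2}{\|Y\|^2}\le4^km^{\tau-k}.
\]
Letting $k\to\infty$ gives $\|KY\|\le2\|Y\|/\sqrt m$, which also holds if $\|KY\|=0$. Hence
\[
    2\,\lvert\Cov(I_u,I_v)\rvert=\lvert\langle Y,KY\rangle\rvert\le\frac{2\|Y\|^2}{\sqrt m}\le\frac1{\sqrt m}.
\]
Finally, $p_ap_b=\Ex[I_uI_v]-\Cov(I_u,I_v)$, and $\Ex[I_uI_v]\le\eta$ by Lemma~\ref{lem:simulation}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

For the types $a$ and $b$ of Lemma~\ref{lem:residual}, Lemma~\ref{lem:spectral} gives
\[
    \frac{4^{-j}}{54}\le p_ap_b\le\eta+\frac1{2\sqrt m}=\frac{4^{-j}}{64},
\]
which is impossible. Hence $\Delta<2^{7t+39}$. \qed

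\end{document}
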